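\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\spin}{\mathfrak{s}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HFhat}{\widehat{\mathit{HF}}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\CFK}{\mathit{CFK}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
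\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Closed components of immersed curve invariants]{The closed components of immersed curve invariants for knot exteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bordered Floer homology of a knot exterior is a distinguished immersed curve together with some null-homologous loops carrying local systems. We determine exactly which decorated loops occur for knots in the three-sphere. There are two conditions: one comes from the Maslov grading, and the other is the first obstruction to lifting a complex from $\F[U,V]/(UV)$ to $\F[U,V]$. In particular, every local system occurs. It follows that there are manifolds that are not of loop type, as Hanselman, Rasmussen, and Watson expected, and knots whose knot Floer complex has no basis that is both horizontally and vertically simplified. The proof shows that every torsion summand of the chain complex of a bifiltered simplicial complex is a summand of the knot Floer complex of a knot in $S^3$.
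\end{abstract}

\maketitle

\section{Introduction}

Hanselman, Rasmussen, and Watson associate with a three-manifold $M$ with torus boundary a collection $\HFhat(M)$ of immersed curves in the punctured torus, each decorated with a local system \cite[Theorem 1.1]{HRW}. This collection is equivalent to the bordered Floer homology of $M$ \cite{LOT}. Their theorem leaves open which decorated curves come from three-manifolds. They knew of no manifold that requires a non-trivial local system, although they expected one to exist, and to our knowledge none has been found since. This paper gives a complete answer for the null-homologous components when $M$ is the exterior of a knot in $S^3$.

\subsection{Loops and their complexes}\label{sub:loops}
Write $\F=\Z/2\Z$, $\sS=\F[U,V]$, and $\sR=\sS/(UV)$. Place a peg at each point $(0,n+\frac12)$ of the plane, $n\in\Z$. A \emph{loop} is an oriented closed curve $\gamma$ in the complement of the pegs which is essential, is not homotopic to a proper power, and meets the vertical axis minimally. The axis cuts $\gamma$ into left and right arcs, and the \emph{length} of an arc is the number of pegs between its endpoints. Let $\wind(\gamma)$ be the sum of the winding numbers of $\gamma$ about the pegs. Let $\rot(\gamma)$ be its rotation number, to which each arc contributes $\frac12$ if it turns counterclockwise and $-\frac12$ otherwise.

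A loop with a local system $A\in\GL_k(\F)$ determines a complex $C(\gamma,A)$ over $\sR$. There is a copy of $\sR^k$ for each intersection with the axis. A left arc of length $\ell$ gives an arrow $U^\ell$ from its lower end to its upper end, and a right arc of length $\ell$ gives an arrow $V^\ell$ from its upper end to its lower end. Thus all arrows run clockwise. One arrow that agrees with the orientation of $\gamma$ is multiplied by $A$ (if there is none, multiply any one arrow by $A^{-1}$).

Let $K\subset S^3$ be a knot with exterior $M$, and let $\CFK(K)$ be its knot Floer complex over $\sS$. We use the following dictionary; see \cite[Theorems 1 and 2]{KWZ}, and also \cite[Section 4]{HRW2} and \cite{Popovic}. The complex $\CFK(K)\otimes\sR$ is homotopy equivalent to the sum of a standard complex and some complexes $C(\gamma_i,A_i)$, and its indecomposable summands are unique. The invariant $\HFhat(M)$ consists of a distinguished curve, which comes from the standard complex, together with the images of the $(\gamma_i,A_i)$ in the punctured torus; the vertical axis is sent to the meridian. We say that $(\gamma,A)$ \emph{occurs} for $K$ if it is part of $\HFhat(M)$ or, equivalently, if $C(\gamma,A)$ is a summand of $\CFK(K)\otimes\sR$.

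When the differential of $C(\gamma,A)$ is read over $\sS$, its square is divisible by $UV$. Let $h_{\gamma,A}$ be the endomorphism of $C(\gamma,A)$ obtained by dividing this square by $UV$ and reducing to $\sR$. It has a term $U^{a-1}V^{b-1}$ for each pair of consecutive arcs, of lengths $a$ on the left and $b$ on the right, that turn in the same direction.

\begin{theorem}\label{thm:main}
A decorated loop $(\gamma,A)$ occurs for some knot in $S^3$ if and only if
\begin{enumerate}
\item[(i)] $\rot(\gamma)=\wind(\gamma)$; and
\item[(ii)] $h_{\gamma,A}$ is null-homotopic.
\end{enumerate}
\end{theorem}

Condition (ii) is a finite problem in linear algebra. It holds for every $A$ unless some arc of length one is adjacent to an arc turning in the same direction, since $h_{\gamma,A}$ is then zero. Necessity of the two conditions is elementary, and the content of the theorem is that there are no others.

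\subsection{Non-trivial local systems}
Let $\gamma_\ell$ be the figure eight with $\ell$ pegs in each lobe. Its complex is a square with sides of length $\ell$. Here $\rot=\wind=0$ and $h_{\gamma_\ell,A}=(UV)^{\ell-1}(I+A)$, viewed as a map between opposite corners of the square. Theorem \ref{thm:main} gives:

\begin{corollary}\label{cor:all}
For every $\ell\ge2$ and every invertible matrix $A$ over $\F$, the decorated loop $(\gamma_\ell,A)$ occurs for some knot in $S^3$. For $\ell=1$ it occurs only if $A=I$. \qed
\end{corollary}

Recall that $M$ is of \emph{loop type} if $\HFhat(M)$ can be represented by curves, not necessarily primitive, with one-dimensional local systems.

\begin{corollary}\label{cor:looptype}
There is a knot $K\subset S^3$ whose exterior is not of loop type. No complex homotopy equivalent to $\CFK(K)$ has a basis that is both horizontally and vertically simplified.
\end{corollary}

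\begin{proof}
For a manifold of loop type, the total monodromy on each primitive curve is conjugate to a permutation matrix. In characteristic two, every Jordan block of a permutation matrix has size a power of two. So it is enough to apply Corollary \ref{cor:all} to a unipotent Jordan block of size three. A basis of the stated kind would exhibit the exterior as being of loop type.
\end{proof}

\begin{corollary}\label{cor:rotation}
There is a knot in $S^3$ for which a loop of non-zero rotation number occurs.
\end{corollary}

\begin{proof}
Take four clockwise arcs of length two followed by two counterclockwise arcs of length three. This loop has $\rot=\wind=-1$ and $h=0$.
\end{proof}

When a summand of the latter kind is drawn in the $(U,V)$-plane, it does not close up. Popovi\'c constructed abstract complexes that are not made of translates of a finite piece, and abstract complexes with no simultaneously simplified basis \cite{Popovic}; he pointed out that no algebraic obstruction to their coming from knots was known. Further abstract examples with local systems appear in Hanselman's survey \cite{Hanselman}.

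\subsection{Bifiltered simplicial complexes}
Let $(X,X_0)$ be a finite simplicial pair. Suppose that each simplex $\sigma$ not in $X_0$ has a label $(a_\sigma,b_\sigma)\in\Z^2$, and that neither coordinate increases on passing to a face. These simplices generate a complex over $\sS$ with
\[\partial\sigma=\sum_\tau U^{a_\sigma-a_\tau}V^{b_\sigma-b_\tau}\,\tau,\]
where $\tau$ runs over the codimension one faces not in $X_0$. Call a complex over $\sS$ \emph{torsion} if its homology is finite dimensional over $\F$.

\begin{theorem}\label{thm:simplicial}
Every torsion summand of such a complex is a summand of $\CFK(K)$ for some knot $K\subset S^3$.
\end{theorem}

The idea is to keep track of many basepoints on one Heegaard diagram, each with its own Maslov grading. A large surgery produces a basepoint whose grading is the minimum, or maximum, of two given ones. Starting from a connected sum of torus knots, these two operations carve out any bifiltered simplicial complex, joined to the remaining generators only by very long arrows. A second construction returns from the surgered manifold to $S^3$, again at the cost of very long arrows. Long arrows cannot disturb a torsion summand. This accounts for the loops with $\rot(\gamma)=0$; the others need one more ingredient, an explicit diagram of genus two.

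Several of the tools are borrowed. The winding region and its small triangles come from the large surgery formula \cite{OSknots,OSrational,Rasmussen}. Placing further basepoints in that region is due to Hedden \cite{HeddenWhitehead}; see also Truong \cite{Truong}. The diagram used to return to $S^3$ is modelled on Hedden's diagrams for cables \cite{HeddenCabling}. The map $h$ is Eisenbud's operator \cite{Eisenbud}, and its role as the obstruction to being a summand of a liftable object goes back to Auslander, Ding, and Solberg \cite{ADS}. The diagram of genus two was suggested by Zemke's comparison of the two natural connected sum maps \cite{ZemkeSum}. Realizing multigraded modules by filtered spaces is a theme of Carlsson and Zomorodian \cite{CZ}.

The method has limits. The knots produced are very large, and we have no control over the rest of their invariants. In particular, we say nothing about the distinguished curve, or about which whole collections of curves occur.

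\subsection*{Organization}
Section \ref{sec:algebra} contains the algebraic preliminaries, including the necessity of (i) and (ii). Section \ref{sec:diagrams} gives the constructions with Heegaard diagrams, and Section \ref{sec:simplicial} proves Theorem \ref{thm:simplicial} in a form that allows coefficients. Section \ref{sec:genus2} treats the diagram of genus two. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}.

\subsection*{Conventions and coefficients}
Complexes over $\sS$ and $\sR$ are free, finitely generated, and bigraded, with $U$, $V$, and $\partial$ in degrees $(-2,0)$, $(0,-2)$, and $(-1,-1)$. A \emph{summand} is a retract up to homotopy and up to an overall shift of the bigrading. As $\sS$ has finite global dimension, quasi-isomorphic complexes over $\sS$ are homotopy equivalent. Some authors exchange left and right in the definition of $C(\gamma,A)$; conditions (i) and (ii) are unaffected. Homotopy classes of disks and triangles are identified with their domains, as in \cite{Lipshitz}.

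\section{Lifts and long arrows}\label{sec:algebra}

\subsection{The two conditions}
Let $C$ be a complex over $\sR$, and lift its differential to a homogeneous map $\tilde\partial$ on a free $\sS$-module $\tilde C$. Write $\tilde\partial^2=UV\tilde h$. Then $\tilde h$ commutes with $\tilde\partial$, and it reduces to a chain map $h_C$ on $C$.

\begin{lemma}\label{lem:lift}
If $C$ is a summand of the reduction of a complex over $\sS$, then $h_C\simeq0$. Conversely, if $h_C\simeq0$, there is a complex $C^\sharp$ over $\sS$, quasi-isomorphic to $C$, such that $C$ is a summand of $C^\sharp\otimes\sR$.
\end{lemma}

\begin{proof}
If $f\colon C\to C'$ is a chain map with lift $\tilde f$, then $[\tilde\partial,\tilde f]=UV\tilde g$ for some $\tilde g$. Taking the commutator with $\tilde\partial$ once more gives $h_{C'}f+fh_C=[\partial,g]$. When $C'$ is a reduction we may take $h_{C'}=0$. The first claim follows on composing with a left inverse of $f$.

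For the converse, put $C^\sharp=\tilde C\oplus\varepsilon\tilde C$ with
\[\partial x=\tilde\partial x+\varepsilon\tilde hx,\qquad\partial(\varepsilon x)=UVx+\varepsilon\tilde\partial x.\]
This squares to zero, and the projection $C^\sharp\to C$ has acyclic kernel. The reduction $C^\sharp\otimes\sR$ is the cone of $h_C$, which splits.
\end{proof}

Now travel once around a loop $\gamma$, counting arcs with a positive sign when they are traversed clockwise. Then
\begin{equation}\label{eq:counts}
\begin{gathered}
\text{the signed number of arcs is }-2\rot(\gamma),\\
\text{the signed total length of the arcs on either side is }-\wind(\gamma).
\end{gathered}
\end{equation}
Arrows $U^\ell$ and $V^\ell$ change the bigrading by $(2\ell-1,-1)$ and $(-1,2\ell-1)$, so each grading changes by $2(\rot(\gamma)-\wind(\gamma))$ in total. Hence $C(\gamma,A)$ admits a bigrading if and only if (i) holds. Together with Lemma \ref{lem:lift}, this proves that (i) and (ii) are necessary.

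\begin{lemma}\label{lem:sink}
If $(\gamma,A)$ satisfies \textup{(i)} and \textup{(ii)}, then some intersection of $\gamma$ with the axis is a \emph{sink}, that is, both arrows point towards it.
\end{lemma}

\begin{proof}
Otherwise all arcs turn in the same direction. By (i) and \eqref{eq:counts} they all have length one, so $h_{\gamma,A}$ is invertible. But a null-homotopic endomorphism of $C(\gamma,A)$ vanishes modulo $(U,V)$.
\end{proof}

\subsection{Long arrows}
For complexes over $\sS$, write $C\prec_NC'$ if, after reducing modulo the ideal $(U^N,V^N)$, the complex $C$ becomes a summand of $C'$. This relation is transitive.

\begin{lemma}\label{lem:long}
For every torsion complex $Z$ there is an $N$ with the following property: if $Z\prec_NC$, then $Z$ is a summand of $C$.
\end{lemma}

\begin{proof}
We may assume that the differential of $Z$ vanishes modulo $(U,V)$. Since $Z$ is torsion, there are $m$ and homotopies $H_U,H_V$ on $Z$ with $[\partial,H_U]=U^m$ and $[\partial,H_V]=V^m$. Take $N>m$. Lift the maps given by $Z\prec_NC$ to homogeneous $\sS$-linear maps $f\colon Z\to C$ and $g\colon C\to Z$.

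Modulo $V^N$ we have $[\partial,f]=U^Ne$, and $e$ is a chain map modulo $V^N$ because $U$ is not a zero divisor in $\sS/(V^N)$. So $f_1=f+U^{N-m}eH_U$ satisfies $[\partial,f_1]=V^Ne'$, where $e'$ is a chain map. Then $f_2=f_1+V^{N-m}e'H_V$ is a chain map that agrees with $f$ modulo $(U,V)$. Correct $g$ to a chain map $g_2$ in the same way, composing with the homotopies on the other side. The chain map $g_2f_2$ is the identity modulo $(U,V)$, so it is an isomorphism.
\end{proof}

It is important that $N$ does not depend on $C$.

\section{Heegaard diagrams with many basepoints}\label{sec:diagrams}

\subsection{Heights}
Let $C$ be a finite dimensional $\Z/2\Z$-graded complex over $\F$ with a fixed homogeneous basis. A \emph{height} on $C$ is an integer valued function $M$ on the basis which lifts the grading and satisfies $M(y)\ge M(x)-1$ whenever $y$ appears in $\partial x$. Two heights determine a complex $C(M,M')$ over $\sS$: give $x$ the bigrading $(M(x),M'(x))$, and give each arrow $x\to y$ the weight
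\[U^{(M(y)-M(x)+1)/2}\,V^{(M'(y)-M'(x)+1)/2}.\]

Given complexes with corresponding families of heights, a map is \emph{filtered} if $M(y)\ge M(x)$ for each height whenever $y$ appears in the image of $x$. For homotopies we require $M(y)\ge M(x)+1$. A \emph{lattice expression} in the heights is a function built from them by taking maxima and minima and adding even constants. It is again a height, and filtered maps and homotopies remain filtered for it.

Let $H=(\Sigma,\ba,\bb)$ be a Heegaard diagram of a rational homology sphere. A \emph{class} $\spin$ is a maximal set of generators joined to each other by domains; these domains are unique up to multiples of $\Sigma$. Let $\CF(H,\spin)$ be the complex spanned by $\spin$ whose differential counts all holomorphic disks of index one. Each point $q$ in the complement of the curves determines a height, up to a constant, by
\[M_q(y)-M_q(x)=2n_q(D)-\mu(D),\qquad D\in\pi_2(x,y).\]
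For two points $w,z$, the complex $\CF(H,\spin)(M_w,M_z)$ is the knot Floer complex of the knot they define, in the given spin$^c$ structure.

For any finite set of basepoints, the filtered homotopy type of $\CF(H,\spin)$ is independent of the almost complex structure. It is also unchanged by stabilizations, and by isotopies and handleslides that avoid the basepoints. Indeed, the usual maps and homotopies count non-negative domains, so the proof for two basepoints \cite{OSknots} applies to any number of them; a general statement is in \cite{AE}.

\begin{definition}
A complex with heights is \emph{realizable} if it is filtered homotopy equivalent to some $\CF(H,\spin)$ as above, with the heights given by basepoints.
\end{definition}

Exchanging $\ba$ and $\bb$ shows that the dual of a realizable complex, with the heights negated, is realizable.

Call a linear endomorphism of $\CF(H,\spin)$ \emph{unitriangular} if it sends each generator $x$ to $x$ plus a sum of generators $y\ne x$ for which $\pi_2(x,y)$ contains a non-negative domain of index zero. Such a domain increases $\sum_qM_q$, where $q$ runs over one point in each region. So a unitriangular map is invertible, and both it and its inverse are filtered for every basepoint.

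\subsection{Connected sums}
Let $H$ be the connected sum of diagrams $H_i=(\Sigma_i,\ba^i,\bb^i)$, formed in regions $B_i$, for $i=1,2$. We allow $H$ to be modified by one finger move, which pushes a $\beta$-edge of $B_2$ through the neck and across an $\alpha$-edge of $B_1$. A basepoint $q$ of $H$ determines a region $q_i$ of each $H_i$. This is the region containing $q$ if $q$ is on the $\Sigma_i$ side of the neck, and is $B_i$ otherwise. The one exception is that when $q$ lies inside the finger, $q_2$ is the region of $H_2$ from which the finger extends.

\begin{lemma}\label{lem:sum}
The complex $\CF(H,\spin_1\times\spin_2)$ with heights $M_q$ is filtered homotopy equivalent to $\CF(H_1,\spin_1)\otimes\CF(H_2,\spin_2)$ with heights $M_{q_1}+M_{q_2}$.
\end{lemma}

\begin{proof}
We follow the proof of the connected sum formula \cite{OSprop,OSknots}. Consider the Heegaard triple
\[(\ba^1\cup\ba^2,\ \bb^1\cup\ba^2,\ \bb^1\cup\bb^2),\]
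in which repeated curves are replaced by small translates. The finger crosses only $\ba^1$, so the first two pairs are $H_1$ and $H_2$ with one-handles attached. Let $\Theta$ denote the top generator in the handles. The maps $x\mapsto x\times\Theta$ and $y\mapsto\Theta\times y$ are chain maps when the corresponding necks are long \cite[Section 4.3]{OSfour}. (Changing the almost complex structure composes them with continuation maps, which count non-negative domains and do not affect what follows.) Counting triangles of index zero then gives a chain map $\Phi$ from the tensor product to $\CF(H,\spin_1\times\spin_2)$.

As $\bb^1$ misses $\ba^2$, the generators of $H$ are the pairs $xy$. For each pair there is a small triangle $\psi$ with corners $x\times\Theta$, $\Theta\times y$, and $xy$. It lies in the thin strips between translated curves and has a unique holomorphic representative. Since these triangles miss the basepoints, $M_q(xy)=M_{q_1}(x)+M_{q_2}(y)$.

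Any triangle counted in $\Phi(x\otimes y)$ has the form $\psi+D+P$, where $D$ is a domain of index zero in $H$ and $P$ is a periodic domain supported in the strips. Looking outside the strips shows that $D\ge0$. If $D=0$ then $P=0$, since a non-zero $P$ is negative on a whole bigon between translates, which $\psi$ does not cover. Hence $\Phi$ is unitriangular.
\end{proof}

\subsection{Winding}\label{sub:winding}
Let $H=(\Sigma,\ba,\beta\cup\bb_0)$ be a diagram of a rational homology sphere, with a distinguished curve $\beta$, and fix a class $\spin$. Let $\delta_0$ be a simple closed curve that meets $\beta$ once and misses $\bb_0$. Identify a thin neighbourhood $\sN$ of $\beta$ with $(\R/\Z)\times[-1,1]$, so that $\ba$ meets it in vertical arcs and $\delta_0$ meets it in $\{0\}\times[-1,1]$. For a large integer $p$, replace the latter arc by the spiral
\[t\mapsto(t,t/p),\qquad-p\le t\le p.\]
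Let $\delta$ be the resulting curve, possibly modified further in the complement of $\sN\cup\bb_0$. Suppose that $H'=(\Sigma,\ba,\delta\cup\bb_0)$ also represents a rational homology sphere. Below, $O(1)$ stands for a quantity bounded independently of $p$.

Translating $\bb_0$ slightly gives a Heegaard triple $(\ba,\delta\cup\bb_0,\beta\cup\bb_0)$. Its last pair represents a connected sum of copies of $S^1\times S^2$, and the top generator $\Theta$ is a cycle. A generator of $H'$ with a coordinate on the spiral is a pair $(x,t)$, where $x$ is a generator of $H$ and $t\in(-p,p)$ reduces to the position of $x$ on $\beta$.

There is a triangle with corners $(x,t)$, $\Theta$, and $x$. It consists of the image in $\sN$ of the Euclidean triangle with vertices $(0,0)$, $(t,0)$, $(t,t/p)$, together with small triangles in the strips along $\bb_0$. We choose the direction of the horizontal coordinate on $\sN$ so that these triangles are positively oriented. They then have index zero and a unique holomorphic representative, as in \cite[Section 4]{OSknots}.

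The boundary of a domain from $x$ to $y$ contains a path in $\beta$ from $x$ to $y$, whose signed length depends only on $x$ and $y$. We may therefore lift the positions of the generators $x\in\spin$ to numbers $t(x)$ so that this length is $t(y)-t(x)$, and so that $t(x)=p/2+O(1)$. Put $\iota(x)=(x,t(x))$, and let $\psi_x$ be the associated triangle.

If $D\in\pi_2(x,y)$, then $\psi_x+D-\psi_y$ has no boundary on $\beta$. After adding periodic domains in the strips, it is a domain from $\iota(x)$ to $\iota(y)$ whose boundary on $\delta$ is the arc of the spiral from $t(x)$ to $t(y)$. So $\iota(\spin)$ lies in a single class $\spin'$, and the $\psi_x$ represent a single spin$^c$ structure. By additivity of multiplicities and of the index, we can normalize the heights of $H'$ so that
\begin{equation}\label{eq:heights}
M_q(\iota(x))=M_q(x)-2n_q(\psi_x).
\end{equation}
The last term vanishes for basepoints outside $\sN$ and the strips.

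\begin{lemma}\label{lem:winding}
There is a chain map $\Phi\colon\CF(H',\spin')\to\CF(H,\spin)$, filtered for all basepoints outside $\sN$, such that $\Phi\circ\iota$ is unitriangular.
\end{lemma}

\begin{proof}
Count holomorphic triangles of index zero with a corner at $\Theta$, in the spin$^c$ structure of the $\psi_x$. This is a chain map, and it is filtered because the triangles are non-negative. A triangle counted in $\Phi(\iota(x))$ has the form $\psi_x+D+P$, where $D$ is a domain of index zero in $H$ and $P$ is a periodic domain in the strips. Every region of $H$ has a point outside $\sN$ and the strips, so $D\ge0$. If $D=0$ then $P=0$, as in the proof of Lemma \ref{lem:sum}.
\end{proof}

To locate the other generators in $\spin'$, cut $\delta$ open at the bottom of the spiral. For generators $x',y'$ of $H'$, let $e(x',y')$ be a cycle that goes from $x'$ to $y'$ along the cut curve and $\bb_0$, and returns along $\ba$. Let $G=H_1(\Sigma)/\langle\ba,\bb_0\rangle$. Then $x'$ and $y'$ are in the same class if and only if $e(x',y')$ is a multiple of $\delta$ in $G$. As $G$ is infinite and $G/\langle\beta\rangle$ is finite, there is a unique homomorphism $\varphi\colon G\to\Q$ with $\varphi(\beta)=1$. For $x\in\spin$ and any generator $(y,t)$ on the spiral,
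\begin{equation}\label{eq:phi}
\varphi\bigl(e(\iota(x),(y,t))\bigr)=t-p/2+O(1),
\end{equation}
and
\begin{equation}\label{eq:cluster}
e(\iota(x),(y,t))=0\text{ in }G\quad\Longrightarrow\quad(y,t)\in\iota(\spin).
\end{equation}
For \eqref{eq:cluster}, push the spiral vertically onto $\beta$. This gives the boundary of a domain in $H$ from $x$ to $y$, with signed length $t-t(x)$ on $\beta$.

\subsection{Maxima and minima}

\begin{proposition}\label{prop:lattice}
A realizable complex remains realizable when any lattice expression is added to its family of heights.
\end{proposition}

\begin{proof}
By induction and duality, it is enough to add $\min(M_a,M_b+2s)$, where $a,b$ are basepoints and $s\in\Z$. Attach a handle with its feet next to $a$ and $b$, and let $\beta$ be its belt circle. Let the new $\alpha$-curve run over the handle and back along an arc that misses the old $\alpha$-curves and the basepoints. This differs from a stabilization by handleslides over $\beta$ that avoid the basepoints. So we may assume that $a$ lies just above $\sN$ and $b$ just below it, both at horizontal coordinate $u\in(0,1)$.

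Choose any $\delta_0$ and wind, with no further modification. Since $\varphi(\delta)=2p+O(1)\ne0$, the diagram $H'$ represents a rational homology sphere. We claim that $\spin'=\iota(\spin)$. For a generator $y'\in\spin'$ on the spiral, \eqref{eq:phi} gives $|\varphi(e(\iota(x),y'))|\le3p/2+O(1)$. So this multiple of $\delta$ is zero, and \eqref{eq:cluster} applies. For a generator off the spiral the value is $p/2+O(1)$, which is not a multiple of $\varphi(\delta)$. This proves the claim. By Lemma \ref{lem:winding}, $\Phi$ is now a filtered isomorphism for the old basepoints.

For $1\le n<p$, let $q_n$ be a point at horizontal coordinate $u$ between the strands of the spiral with parameters $u+n-1$ and $u+n$. Put $m(x)=\lceil t(x)-u\rceil$. Then $n_{q_n}(\psi_x)=\max(0,m(x)-n)$, so by \eqref{eq:heights} we have, on $\spin'$,
\[M_{q_n}=\min(M_a,\ M_a-2m+2n).\]
The vertical segment from $q_1$ to $b$ misses the boundaries of the domains between generators in $\iota(\spin)$. Hence $M_{q_1}=M_a-2m+2$ differs from $M_b$ by a constant. It follows that $M_{q_n}=\min(M_a,M_b+2s)$ for some $n=p/2+O(1)$, which is available once $p$ is large. Finally, $\Phi$ and its inverse are filtered for this height, since they are filtered for $M_a$ and $M_b$.
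\end{proof}

\subsection{Returning to the three-sphere}

\begin{proposition}\label{prop:descent}
Let $C$ be realizable with heights $M,M'$. For every $N$ there is a knot $K\subset S^3$ with $C(M,M')\prec_N\CFK(K)$.
\end{proposition}

\begin{proof}
Realize $C$ by a doubly pointed diagram of a rational homology sphere $Y$, and present $Y$ by surgery on a framed link in $S^3$. The linking matrix is non-degenerate, so after handleslides its leading principal minors are all non-zero. Undoing the surgeries one at a time gives a sequence of rational homology spheres from $Y$ to $S^3$, each obtained from the last by integral surgery on a knot. By transitivity of $\prec_N$, it is enough to carry out one step.

We may thus assume that the complex is realized by $H=(\Sigma,\ba,\beta\cup\bb_0)$ with basepoints $w,z$, and that replacing $\beta$ by a curve $\delta_0$ as in Section \ref{sub:winding} gives the next manifold in the sequence. After a finger move on $\beta$, the point $w$ lies just above $\sN$. Let $\sN'$ be a parallel annulus just above $w$. Form $\delta$ by winding $2p$ times in $\sN$ as before, and then $2p$ times in the opposite direction in $\sN'$. If $w$ is ignored, the two twists cancel. So $H'$, with the basepoints $w$ and $z$, represents a knot in the next manifold.

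Let $\Lambda=H_1(\Sigma\setminus\{w,z\})/\langle\ba,\bb_0\rangle$. Let $\nu\in\Lambda$ be a small circle about $w$, oriented so that the core of $\sN'$ is $\beta-\nu$. We have $\Lambda/\langle\nu\rangle=G$, and $\Lambda/\langle\beta\rangle$ is the homology of the exterior of a knot in a rational homology sphere, with meridian $\nu$. Hence $\beta,\nu$ is a basis of $\Lambda\otimes\Q$. In these coordinates $\delta_0=(r,l)$ with $r\ne0$, and $\delta=(r,l+2p)$.

Let $x\in\spin$ and $y'\in\spin'\setminus\iota(\spin)$. In $\Lambda$ we have
\[e(\iota(x),y')=k\delta+j\nu,\]
where $k\in\Z$ and $|j|$ is the difference between the Alexander gradings $(M_w-M_z)/2$ of the two generators. We show that $|j|\ge p/2-O(1)$.

Suppose first that $y'$ is on the spiral in $\sN$. Then the second coordinate of $e(\iota(x),y')$ is $O(1)$, so $j=-k(l+2p)+O(1)$. By \eqref{eq:cluster}, $k\ne0$, and the bound follows. Otherwise, the path along $\delta$ from $\iota(x)$ to $y'$ runs to the top of the first spiral and then makes $t'$ turns in $\sN'$, for some $t'\in[0,2p]$. Thus
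\[e(\iota(x),y')=(p/2-t',\,t')+O(1).\]
Adding the two coordinates gives $j=p/2-k(2p+l+r)+O(1)$, and the bound follows for every integer $k$.

So when $p$ is large, every arrow between $\iota(\spin)$ and its complement in $\spin'$ has weight in $(U^N,V^N)$. Modulo this ideal the span of $\iota(\spin)$ is a direct summand, and by Lemma \ref{lem:winding} the map $\Phi$ takes it isomorphically onto $\CF(H,\spin)(M_w,M_z)$.
\end{proof}

\section{Simplicial complexes as summands}\label{sec:simplicial}

Let $E$ be a realizable complex with heights $M_1,\dots,M_k$, and let $(X,X_0)$ be a finite simplicial pair. Suppose that each simplex $\sigma$ not in $X_0$ is assigned lattice expressions $\lambda_\sigma,\lambda'_\sigma$ in the $M_j$, with $\lambda_\tau\ge\lambda_\sigma$ and $\lambda'_\tau\ge\lambda'_\sigma$ whenever $\tau\subset\sigma$. Then
\[\dim\sigma+\lambda_\sigma(x)\qquad\text{and}\qquad\dim\sigma+\lambda'_\sigma(x)\]
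are heights on the basis $\sigma\otimes x$ of $C_*(X,X_0)\otimes E$. Denote the associated complex over $\sS$ by $C(X,X_0;E)$.

\begin{theorem}\label{thm:coefficients}
Every torsion summand of $C(X,X_0;E)$ is a summand of $\CFK(K)$ for some knot $K\subset S^3$.
\end{theorem}

Theorem \ref{thm:simplicial} is the case $E=\F$, with $\lambda_\sigma=-2a_\sigma$ and $\lambda'_\sigma=-2b_\sigma$.

\begin{proof}
By Lemma \ref{lem:long} and Proposition \ref{prop:descent}, it is enough to find, for each $N$, a realizable complex $C$ with heights $L_1,L_2$ such that $C(X,X_0;E)\prec_NC(L_1,L_2)$.

\subsubsection*{Step 1: Pass to a full simplex}
Let $\{1,\dots,n\}$ be the vertices of $X$, and extend $\lambda$ to all subsets $\sigma$ of this set as follows. If $\sigma$ is empty or lies in $X_0$, use the maximum of the given expressions plus $2N$. If $\sigma$ is non-empty and not in $X$, use their minimum minus $2N$. Extend $\lambda'$ in the same way. The extensions are still order reversing, and arrows between simplices of different kinds have weight in $(U^N,V^N)$. So it suffices to treat the augmented chain complex of the full simplex. Fix an even $B$ with $|\lambda_\sigma-M_1|\le B$ and $|\lambda'_\sigma-M_1|\le B$ for all $\sigma$.

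\subsubsection*{Step 2: Find a cube in a connected sum}
Let $a\ge N+B$. By \cite{OSlens}, the torus knot $T_{2a,2a+1}$ has the staircase complex with generators $x_0,\dots,x_{4a-2}$ and differential
\[\partial x_{2i-1}=U^ix_{2i-2}+V^{2a-i}x_{2i}.\]
Call it $T$, with heights $M_w,M_z$. Put $\xi=x_{2a-1}$ and $\eta=x_{2a-2}$. They are joined by an arrow $U^a$, and every other arrow that begins or ends at either of them is $V^\ell$ with $\ell\ge a$. Normalize $M_w-M_z$ to vanish on $\eta$, so that it equals $-2a$ on $\xi$.

On $C=T^{\otimes n}\otimes E$, let $L$ be the sum of the heights $M_z$ of the $n$ factors, and let $F_i$ be $M_w-M_z$ in the $i$th factor. Form connected sums at the basepoint of $M_1$ and the points $z$. Lemma \ref{lem:sum} shows that $C$ is realizable with the heights $L+M_j$ and $L+M_1+F_i$.

Identify a subset $\sigma$ with the generator of $T^{\otimes n}$ that has $\xi$ in the factors $i\in\sigma$ and $\eta$ in the others. Call these generators, tensored with those of $E$, the \emph{cube}. The arrows within the cube are those of the augmented simplex tensored with $E$, and $L$ equals $\dim\sigma$ there up to a constant.

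\subsubsection*{Step 3: Choose the heights}
Define
\[L_1=\max_\tau\ \min\Bigl(L+\lambda_\tau,\ \min_{i\notin\tau}\,(L+M_1+F_i+B)\Bigr),\]
where $\tau$ runs over all subsets and the inner minimum is omitted when $\tau$ is the full set. Define $L_2$ in the same way using $\lambda'$. These are lattice expressions in the heights of Step 2, so $C$ is realizable with heights $L_1,L_2$ by Proposition \ref{prop:lattice}.

Evaluate $L_1$ on the cube at $\sigma$. If $\tau\supset\sigma$, the $\tau$ term is $L+\lambda_\tau$. This is at most $L+\lambda_\sigma$, with equality for $\tau=\sigma$. If $\tau\not\supset\sigma$, the $\tau$ term is at most $L+M_1+B-2a\le L+\lambda_\sigma$. Thus $L_1=L+\lambda_\sigma$, and likewise $L_2=L+\lambda'_\sigma$, as required.

On every generator of $C$, the height $L_1$ lies between $L+\lambda_{\{1,\dots,n\}}$ and $L+\lambda_\varnothing$. So it is within $B$ of $L+M_1$. An arrow between the cube and its complement comes from an arrow $V^\ell$ with $\ell\ge a$ in one copy of $T$. It raises $L+M_1$ by $2\ell-1$, so its weight in $C(L_1,L_2)$ is divisible by $U^{\ell-B}$, and hence by $U^N$. The cube is therefore a summand modulo $(U^N,V^N)$.
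\end{proof}

\section{A diagram of genus two}\label{sec:genus2}

The complexes in Theorem \ref{thm:simplicial} carry a third grading, the dimension of a simplex, which every arrow lowers by one. By \eqref{eq:counts}, a loop with $\rot(\gamma)\ne0$ has no such grading. In this section we find coefficients $E$ that allow the dimension to be shifted by two.

\subsection{Probes}
Let $E$ have heights $M_1,\dots,M_k$. Unroll it to a $\Z$-graded complex with basis $[x,d]$, where $d$ has the parity of $x$, by letting each arrow $x\to y$ give arrows $[x,d]\to[y,d-1]$. The \emph{position} of a basis element is
\[\pos[x,d]=\bigl((M_j(x)-d)/2\bigr)_{j=1}^k\in\Z^k.\]
Order $\Z^k$ coordinatewise and put $\one=(1,\dots,1)$. The differential does not decrease position, and lowering $d$ by two adds $\one$. For a Heegaard diagram, an arrow changes the position by the vector of multiplicities of its domain.

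A set $I\subset\Z^k$ is \emph{convex} if it contains every point lying between two of its points. The basis elements with position in such a set span a subquotient complex $E(I)$. Filtered homotopy equivalences induce homotopy equivalences of these subquotients, compatibly with inclusions and quotients. Call $I$ \emph{narrow} if it is finite, convex, and contains no pair $\bs,\bs+\one$.

\begin{definition}
A \emph{probe} is a pair $(I,n)$ with $n\in\Z$, where $I$ is narrow and $E(I)$ has one-dimensional homology. Let $\sim$ be the equivalence relation on probes generated by two moves.
\begin{enumerate}
\item[(a)] $(I,n)\sim(I',n)$ if $I$ is upward or downward closed in $I'$, and the resulting map between $E(I)$ and $E(I')$ is a quasi-isomorphism.
\item[(b)] $(I,n)\sim(I',n+1)$ if the disjoint union $J=I\sqcup I'$ is narrow, $I'$ is upward closed in $J$, and $E(J)$ is acyclic.
\end{enumerate}
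\end{definition}

The relation is preserved by shifting $n$ and by translating by $\one$. We write $(\bs,n)$ for $(\{\bs\},n)$. If $I$ contains the position of exactly one basis element, say $\bs$, then two moves of type (a) give $(I,n)\sim(\bs,n)$.

\begin{proposition}\label{prop:seed}
There is a realizable $E$ with exactly one basis element in position $\mathbf 0$, such that $(\mathbf 0,0)\sim(c\one,2c)$ for every $c\in\Z$.
\end{proposition}

\subsection{The diagram}
A finger move on the standard genus one diagram of $S^3$ gives a diagram with three generators, two bigons, and one further region. We use both mirror images. The diagram $H_1$ has bigons $B_1$ from $x_1$ to $y_1$ and $Q_1$ from $x_1$ to $y_1'$. The diagram $H_2$ has bigons $B_2$ from $x_2$ to $y_2$ and $Q_2$ from $x_2'$ to $y_2$. Call the remaining regions $O_1$ and $O_2$.

Form the connected sum in $B_1$ and $B_2$, so that these bigons become an annulus. Make two disjoint finger moves across this annulus. The first pushes the $\beta_2$-edge across the $\alpha_1$-edge, creating points $u,u'$ and a bigon $D_3$ at its tip. The second pushes the $\beta_1$-edge across the $\alpha_2$-edge, creating points $v,v'$ and a bigon $D_4$ at its tip. The result is a diagram $H$ of $S^3$ with nine old generators and four new ones, $uv$, $u'v$, $uv'$, and $u'v'$.

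The fingers cut the annulus into two rectangles. Going around either one, we pass along $\alpha_1,\beta_1,\alpha_2,\beta_2$ in turn, up to reversing the order. So its two old corners are opposite, and are either both initial or both terminal. Label the new points so that the rectangles are $D_1\in\pi_2(x_1x_2,uv)$ and $D_2\in\pi_2(u'v',y_1y_2)$. At each new point, the tip and the rectangle occupy opposite quadrants. Thus $D_3$ goes from $u'$ to $u$, and $D_4$ goes from $v'$ to $v$. Each of these embedded bigons and rectangles has a unique holomorphic representative, and we have arrows
\begin{equation}\label{eq:zigzag}
x_1x_2\xrightarrow{D_1}uv\xleftarrow{D_3}u'v\xleftarrow{D_4}u'v'\xrightarrow{D_2}y_1y_2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:seed}]
Let $E=\CF(H)$, with one basepoint in each of the eight regions
\[D_1,\ D_2,\ D_3,\ D_4,\ O_1,\ O_2,\ Q_1,\ Q_2,\]
and normalize so that $\pos[x_1x_2,0]=\mathbf 0$. Distinct basis elements have distinct positions, since a domain with constant multiplicity is a multiple of $\Sigma$. Let $\be_j$ be the $j$th coordinate vector. Each arrow in \eqref{eq:zigzag} gives an acyclic complex $E(\{\bs,\bs+\be_j\})$, and so a move of type (b). Combining the four moves gives
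\begin{equation}\label{eq:first}
(\mathbf 0,0)\sim(\bs_0,0),\qquad\text{where }\bs_0=\be_1+\be_2-\be_3-\be_4=\pos[y_1y_2,0].
\end{equation}

Now forget the basepoint in $D_4$. The second finger can then be retracted. By Lemma \ref{lem:sum}, $E$ with its seven remaining heights is filtered homotopy equivalent to $E'=\CF(H_1)\otimes\CF(H_2)$. In $E'$ the $D_1$ and $D_2$ coordinates agree. The six coordinates $(D_1,D_3,O_1,O_2,Q_1,Q_2)$ correspond to the pairs of regions
\[(B_1,B_2),\ (O_1,O_2),\ (O_1,B_2),\ (B_1,O_2),\ (Q_1,B_2),\ (B_1,Q_2).\]
So the position of a basis element of $E'$ is a multiple of $\one$ plus one vector from each column of the following table.
\[\begin{array}{ll@{\qquad\qquad}ll}
x_1:&(0,0,0,0,0,0)&x_2:&(0,0,0,0,0,0)\\
y_1:&(1,0,0,1,0,1)&y_2:&(1,0,1,0,1,0)\\
y_1':&(0,0,0,0,1,0)&x_2':&(1,0,1,0,1,-1)
\end{array}\]
The arrows $[x_1x_2,0]\to[y_1x_2,-1]\to[y_1y_2,-2]$ of $E'$ join the positions
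\[\br_0=(0,0,0,0,0,0),\qquad\br_1=(1,0,0,1,0,1),\qquad\br_2=(2,0,1,1,1,1).\]
Consider the boxes in $\Z^7$ between $\br_0$ and $\br_1$, and between $\br_1$ and $\br_2$. In both, the second coordinate is zero. So the boxes are narrow, and a position in either involves no multiple of $\one$. In the first box, the third coordinate forces $x_2$ and the fifth excludes $y_1'$. In the second, the fourth coordinate forces $y_1$ and the sixth excludes $x_2'$. Each box therefore contains just the two ends of one arrow. A move of type (b) followed by one of type (a), for each box, gives
\[(\br_0,0)\sim(\br_1,1)\sim(\br_2,2)\qquad\text{for }E'.\]

To transfer these moves to $E$, replace each set $I\subset\Z^7$ that appears by its product $\tilde I$ with a long interval in the $D_4$ coordinate. Then $\tilde I$ is narrow and $E(\tilde I)\simeq E'(I)$, so $(\tilde\br_0,0)\sim(\tilde\br_2,2)$. The $D_1$ and $D_2$ coordinates of the four new generators differ, so the segments $\tilde\br_0$ and $\tilde\br_2$ contain only old generators. These are $[x_1x_2,0]$ and $[y_1y_2,-2]$ respectively. Hence
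\[(\mathbf 0,0)\sim(\bs_0+\one,2).\]
Translating and shifting \eqref{eq:first} gives $(\bs_0+\one,2)\sim(\one,2)$. This is the case $c=1$, and the general case follows by translating and shifting again.
\end{proof}

\section{Realizing a decorated loop}\label{sec:proof}

Fix $(\gamma,A)$ satisfying (i) and (ii), and let $E$ be as in Proposition \ref{prop:seed}. We will construct a complex $C(X,X_0;E)$ that is quasi-isomorphic to $C(\gamma,A)$. We first build it as a diagram of vector spaces, and then as a diagram of spaces.

\subsection{Diagrams of complexes}
Consider the poset
\[\sP=\{(\bs,\bs')\in\Z^8\times\Z^8:\bs-\bs'\in\Z\one\}.\]
A \emph{diagram} is a functor from $\sP$ to chain complexes over $\F$, concentrated in a bounded range of degrees. Write $T[n]$ for the diagram $T$ with its degrees raised by $n$. Define
\[T\otimes E=\bigoplus_{x,d,d'}T\bigl(\pos[x,d],\pos[x,d']\bigr),\]
where an element of degree $n$ in the summand $(x,d,d')$ has bigrading $(d+n,d'+n)$. The differential is that of $T$, plus the structure map to the summand $(y,d-1,d'-1)$ for each arrow $x\to y$. The variables $U$ and $V$ act by the structure maps that lower $d$ and $d'$, respectively, by two. Filtering by $d$ shows that this construction preserves quasi-isomorphisms.

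The \emph{free} diagram at $\pi\in\sP$ is $\F$ at all points $\ge\pi$ and zero elsewhere. If $T$ is free at $(\bs,\bs')$, then $T\otimes E=E(\lambda_{\bs},\lambda_{\bs'})$, where
\[\lambda_{\bs}=\min_j(M_j-2s_j).\]
Now suppose that the simplices of a pair $(X,X_0)$ have labels in $\sP$ that do not increase on passing to faces. The relative chains on the simplices with label $\le\pi$ form a diagram $T_X$, built from one free diagram for each simplex not in $X_0$. So
\begin{equation}\label{eq:TX}
T_X\otimes E=C(X,X_0;E),
\end{equation}
where a simplex labelled $(\bs,\bs')$ is assigned the expressions $\lambda_{\bs},\lambda_{\bs'}$.

For a narrow set $I$ and $a,b\in\Z$, let $T_I^{a,b}$ be the diagram that is $\F$ at the points with
\[\min(\bs-a\one,\ \bs'-b\one)\in I,\]
and zero elsewhere. Its structure maps are the identity wherever possible. We record three properties.

First, $T_I^{a,b}\otimes E=E(I)\otimes_\F\sR$, with bigrading shifted by $(-2a,-2b)$; here $UV$ acts as zero because $I$ is narrow. Also $T_{I+\one}^{a,b}=T_I^{a+1,b+1}$.

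Second, the structure maps give morphisms $T_I^{a+\ell,b}\to T_I^{a,b}$ and $T_I^{a,b+\ell}\to T_I^{a,b}$. These induce multiplication by $U^\ell$ and $V^\ell$, and we give them the same names. A composite of $U^\ell$ and $V^{\ell'}$ with $\ell,\ell'>0$ is zero.

Third, $T_I^{a,b}$ has a finite resolution by finite sums of free diagrams. To see this, view the indicator functor of $I$ on $\Z^8$ as a multigraded module over a polynomial ring, and choose a finite free resolution. Pulling back along the displayed map $\sP\to\Z^8$ is exact. It takes the free module at $\br$ to the free diagram at $(\br+a\one,\br+b\one)$.

\subsection{The diagram of a loop}

\begin{lemma}\label{lem:diagram}
There is a diagram $T$ such that $T\otimes E$ is quasi-isomorphic to $C(\gamma,A)$ over $\sS$, and which has the following form. It is a finite sum of terms $T_I^{a,b}[n]$. Each non-zero component of its differential, which we call an arrow, is the identity at every point where its source and target are both non-zero. The composite of any two arrows is zero.
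\end{lemma}

\begin{proof}
By Lemma \ref{lem:sink} the loop has a sink. Cut it open there, so that the sink is replaced by two ends. Label the first end by $(a,b,n)=(0,0,0)$, and propagate labels along the resulting path. The rule is that an arrow $U^\ell$ subtracts $(\ell,0,1)$ and an arrow $V^\ell$ subtracts $(0,\ell,1)$. By (i) and \eqref{eq:counts}, the other end has label $(c,c,2c)$, where $c=\rot(\gamma)$.

Place $T_{\{\mathbf 0\}}^{a,b}[n]$ at the point labelled $(a,b,n)$, and join these terms by the morphisms $U^\ell$ and $V^\ell$. Abbreviating $T_I^{0,0}$ to $T_I$, the two ends are $T_{\{\mathbf 0\}}[0]$ and $T_{\{c\one\}}[2c]$. By Proposition \ref{prop:seed}, the corresponding probes are related by a sequence of moves. We rejoin the ends using one bridge for each move, with consecutive bridges sharing an end. For a move of type (a), name the sets so that the inclusion or quotient goes from $T_I$ to $T_{I'}$, and use
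\[T_I[n]\xleftarrow{\ \mathrm{id}\ }T_I[n+1]\longrightarrow T_{I'}[n].\]
For a move of type (b), use
\[T_I[n]\longleftarrow T_J[n+1]\longleftarrow T_{I'}[n+2]\xrightarrow{\ \mathrm{id}\ }T_{I'}[n+1].\]
Finally, take as many copies of everything as the rank of the local system, and insert $A^{\pm1}$ on the same arrow as in $C(\gamma,A)$. This defines $T$. No arrow leaves an end of a bridge. So the only composites of two arrows are those of $U^\ell$ with $V^{\ell'}$, and those of the form $T_{I'}\to T_J\to T_I$. All of these vanish.

After tensoring with $E$, one copy of the chain of bridges becomes $\mathcal B\otimes_\F\sR$ for a complex $\mathcal B$ over $\F$. The inclusion of either end of a bridge is a quasi-isomorphism. This is immediate in case (a). In case (b), the quotient by the left end is acyclic because $E(J)$ is, and the quotient by the right end is the total complex of a short exact sequence. Hence $\mathcal B$ has one-dimensional homology, generated by either of its two extreme ends. The quasi-isomorphism $\mathcal B\to\F$ sends both to $1$, and induces a quasi-isomorphism $T\otimes E\to C(\gamma,A)$.
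\end{proof}

\begin{lemma}\label{lem:space}
For $T$ as in Lemma \ref{lem:diagram}, there is a finite simplicial pair $(X,X_0)$, labelled in $\sP$, such that $T_X$ is quasi-isomorphic to a shift of $T$.
\end{lemma}

\begin{proof}
Shift $T$ so that the degree of each term is larger than the number of arrows leaving it, and number those arrows. For $\pi\in\sP$ we define a semi-simplicial set $Y(\pi)$, that is, a $\Delta$-complex. It has a base simplex in each dimension up to the top degree of $T$, all of whose faces are base simplices. It also has a simplex for each term of $T$ that is non-zero at $\pi$, of dimension equal to the degree of that term. The $i$th face of this simplex is the target of its $i$th arrow, if there is one and the target is non-zero at $\pi$. Otherwise it is the base simplex.

Since composites of arrows vanish, every face of a face is a base simplex, and the simplicial identities hold. The structure maps of $T$ make $Y$ into a functor. Its chains relative to the base simplices are $T$.

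Let $\sP_0\subset\sP$ be a finite set containing the generators of finite free resolutions of all the terms of $T$. Form the homotopy colimit of $Y$ over $\sP_0$. It has a cell $\Delta^m\times\sigma$ for each chain $\pi_0<\dots<\pi_m$ in $\sP_0$ and each simplex $\sigma$ of $Y(\pi_0)$. Label this cell by $\pi_m$; labels do not increase on passing to faces. The cells for which $\sigma$ is a base simplex form a subcomplex. The diagram of relative cellular chains is the bar complex
\[\mathrm{Bar}(T)(\pi)=\bigoplus_{\pi_0<\dots<\pi_m\le\pi}T(\pi_0)[m].\]

This construction is exact in $T$ and has a natural augmentation to $T$. The augmentation is a quasi-isomorphism for the free diagram at any $\rho\in\sP_0$, because the poset $\{\pi'\in\sP_0:\rho\le\pi'\le\pi\}$ has a least element when $\rho\le\pi$ and is empty otherwise. By the choice of $\sP_0$, it is a quasi-isomorphism for each term of $T$, and hence for $T$.

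The cells are products of simplices glued along faces, so the second barycentric subdivision is a simplicial pair $(X,X_0)$. Give each simplex the label of the cell that contains its interior. Subdivision is then a quasi-isomorphism from $\mathrm{Bar}(T)$ to $T_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity was proved in Section \ref{sec:algebra}. Suppose that (i) and (ii) hold, and put $C=C(\gamma,A)$. By \eqref{eq:TX} and Lemmas \ref{lem:diagram} and \ref{lem:space}, there is a complex $C(X,X_0;E)$ quasi-isomorphic to $C$, up to a shift. It is therefore homotopy equivalent to the complex $C^\sharp$ of Lemma \ref{lem:lift}. It is torsion, since $C$ becomes acyclic when either $U$ or $V$ is inverted.

By Theorem \ref{thm:coefficients}, $C^\sharp$ is a summand of $\CFK(K)$ for some knot $K\subset S^3$. By (ii) and Lemma \ref{lem:lift}, $C$ is a summand of $C^\sharp\otimes\sR$, and hence of $\CFK(K)\otimes\sR$. Thus $(\gamma,A)$ occurs for $K$.
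\end{proof}

\begin{remark}
The knots in Theorems \ref{thm:main} and \ref{thm:simplicial} may be taken to be hyperbolic. Silver and Whitten show that every knot $K$ admits a ribbon concordance to a hyperbolic knot $K'$ \cite{SW}, and Zemke shows that $\CFK(K)$ is then a summand of $\CFK(K')$ \cite{ZemkeRibbon}.
\end{remark}

\end{document}
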